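\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Random generation of the Nottingham group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a finite field and let $G$ be the automorphism group of the profinite algebra $k[[t]]$. We prove that two random elements of $G$ generate an open subgroup with probability $1$. In particular this holds for the Nottingham group, in every characteristic, which confirms a conjecture of Shalev. In odd characteristic the conclusion persists when the two elements are drawn from prescribed non-trivial conjugacy classes, unless both classes consist of involutions. The main tool is a structure theorem for closed subgroups of infinite index. In odd characteristic it says that such a subgroup preserves either a subfield of $k((t))$ or a subspace of its Lie algebra of derivations. We obtain it by recovering a local field from the associative algebra that the subgroup generates.
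\end{abstract}

\subjclass[2020]{Primary 20E18; Secondary 20P05, 16W20}

\maketitle

\section{Introduction}

Two random elements generate a large finite simple group with probability close to $1$, and a profinite group is generated with positive probability by finitely many random elements exactly when it has polynomial maximal subgroup growth \cite{MSh}. Sercombe and Shalev \cite{SS} developed the corresponding theory for finite and profinite associative algebras. They also showed that generators of a simple algebra may be drawn from prescribed families, such as the matrices with a given characteristic polynomial. In each case one classifies the maximal subobjects and then bounds the probability of landing in one of them.

For a finitely generated pro-$p$ group, or local profinite algebra, all maximal subobjects are visible in one finite quotient, so this method says little about what random elements do generate. The appropriate invariant of a profinite group $\Gamma$ is the probability $Q(\Gamma,d)$ that $d$ Haar-random elements topologically generate an \emph{open} subgroup. Mann \cite{Ma} showed that $Q(\Gamma,d)=1$ for some $d$ if $\Gamma$ has polynomial subgroup growth. Barnea and Larsen \cite{BL} proved that $Q(\Gamma,2)=1$ for compact open subgroups of semisimple groups over local fields, provided that the universal covering map is separable. Their proof rests on Pink's structure theory \cite{Pi} of compact linear groups.

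This paper treats the basic non-linear example. Let $k=\F_q$ have characteristic $p$, let $\OO=k[[t]]$ and $K=k((t))$, and let
$$G=\Aut(\OO)=\Aut(K)$$
be the group of ring automorphisms. The \emph{Nottingham group} $N$ is the open subgroup of $G$ that acts trivially on $\OO/t^2\OO$. Shalev conjectured that $Q(N,2)=1$; see the surveys \cite{Sh,Ca2} for background. The difficulty is that $N$ has very many subgroups, since every countably based pro-$p$ group embeds in it \cite{Ca1}. Szegedy \cite{Sz} proved that random elements of $N$ generate an abstract free group. Barnea and Shalev \cite{BS} restricted the Hausdorff dimensions of closed subgroups, and large subgroups of infinite index were constructed by Barnea and Klopsch \cite{BK} and by Ershov \cite{Er}. As far as we are aware, it was not known whether $Q(N,d)=1$ for any $d$.

Throughout, $\langle x,y\rangle$ denotes the closed subgroup generated by $x$ and $y$.

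\begin{thm}\label{main}
Let $k$ be any finite field and let $y\in G$ have infinite order. Then $\langle x,y\rangle$ is open for almost every $x\in G$. Moreover $Q(\Gamma,2)=1$ for every open subgroup $\Gamma$ of $G$. In particular $Q(N,2)=1$.
\end{thm}

This has the following consequences for profinite and finite algebras.

\begin{cor}\label{algebras}
$(i)$ Let $\Lambda$ be a commutative profinite $k$-algebra that is a Noetherian local domain of Krull dimension $1$. Then $Q(\Aut(\Lambda),2)=1$.

$(ii)$ For every $\epsilon>0$ there is a constant $b=b(q,\epsilon)$ such that, for all $n$, two random elements of $\Aut_k(k[t]/(t^n))$ generate a subgroup of index at most $b$ with probability at least $1-\epsilon$.
\end{cor}

We next prescribe the conjugacy classes of the generators, in the spirit of \cite[Theorem 1.7]{SS} for algebras and \cite{LiSh} for finite classical groups.

\begin{thm}\label{classes}
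Let $p$ be odd and let $x,y\in G$ be non-trivial elements that are not both involutions. Then $\langle x,gyg^{-1}\rangle$ is open for almost every $g\in G$.
\end{thm}

The conditions on $x$ and $y$ are necessary, because $G$ is not virtually procyclic. Any two non-trivial elements of $N$ satisfy them. For example, two random conjugates of an element of order $p$ almost surely generate an open subgroup of $N$.

To state the underlying structure theorem, let $\partial=d/dt$ and let $W=K\partial$ be the Lie algebra of derivations of $K$. The group $G$ acts on $W$ by conjugation. We write $K^{p^r}$ for the field of $p^r$-th powers. A \emph{local subfield} is an infinite closed subfield $E$ of $K$, and we call it \emph{separable} if $K/E$ is separable.

\begin{thm}\label{structure}
Let $p$ be odd and let $H$ be a closed subgroup of $G$.

$(i)$ $H$ has infinite index if and only if it stabilises a separable local subfield $E\ne K$, or a $K^{p^r}$-subspace $U$ with $0\ne U\subsetneq W$ for some $r\ge1$.

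$(ii)$ Suppose that $p\ge5$ and $H$ is infinite. Then either $H$ stabilises a $K^p$-subspace of $W$ of dimension $1$, $2$ or $3$, or $H$ is open in the stabiliser of a separable local subfield.
\end{thm}

Theorem \ref{structure} plays the role that the classification of maximal subalgebras plays in \cite{SS}, and that Pink's theorem plays in \cite{BL}. The three dimensions in $(ii)$ arise from translations, affine maps and fractional linear maps with coefficients in $K^p$. Part $(i)$ is false for $p=2$, when $G$ itself stabilises $K^2\partial$. Theorem \ref{two} is a substitute that suffices for Theorem \ref{main}. We do not know whether Theorem \ref{classes} holds for $p=2$.

The idea of the proof is to study the associative algebra generated by $H$ acting on $W$. A polynomial identity for vector fields produces elements of this algebra that are close to multiplication operators. The ratios of these operators form a local subfield, and this field controls $H$. Recovering functions from vector fields by identities is an idea of Razmyslov \cite{Ra}, and the field is analogous to the trace field in \cite{Pi}. The probabilistic estimates are a profinite version of the fixed point ratio method of \cite{GK}.

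Section \ref{prelim} collects basic facts, and Section \ref{mult} constructs the field just described. Theorem \ref{structure} is proved in Section \ref{odd}, and its substitute in characteristic $2$ in Section \ref{even}. We deduce Theorem \ref{main} and Corollary \ref{algebras} in Section \ref{proofmain}, and Theorem \ref{classes} in Section \ref{proofclasses}.

\section{Preliminaries}\label{prelim}

Let $v$ be the valuation of $K$ with $v(t)=1$; it is preserved by $G$. Let $\mu$ be the Haar probability measure on $G$. For $n\ge1$ let $N_n$ be the kernel of the action of $G$ on $\OO/t^{n+1}\OO$. We write $f'=\partial f$, $J(g)=g(t)'$ and $E_r=K^{p^r}$.

Every local subfield has the form $E=k'((\pi))$ with $k'\subseteq k$, and $[K:E]$ is finite. It is separable if and only if $\pi'\ne0$, that is, $E\not\subseteq K^p$. In general $E=M^{p^r}$ for a unique separable local subfield $M$ and a unique $r\ge0$. Since $\Aut(K/E)$ is finite,
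\begin{equation}\label{fixed}
\text{an infinite subgroup of $G$ fixes no element of $K\setminus k$.}
\end{equation}

A \emph{valued $E$-space} is a finite-dimensional $E$-space $V$ with an ultrametric valuation $v:V\setminus\{0\}\to\Z$ such that $v(zw)=v(z)+v(w)$. Put $V_n=\{w: v(w)\ge n\}$. For an additive map $a$ between valued spaces put $v(a)=\inf_{w\ne0}(v(aw)-v(w))$. Limits of operators refer to this valuation. For vectors or operators, $a\equiv b\pmod n$ means $v(a-b)\ge n$. Subspaces, quotients, direct sums and spaces of linear maps are again valued. We use freely that all valuations on $V$ are equivalent, and that subspaces are closed.

We value $W$ and $\Omega=K\,dt$ by $v(f\partial)=v(f)-1$ and $v(f\,dt)=v(f)+1$. The group $G$ acts on both, semilinearly and isometrically, by
$$g(f\partial)=g(f)J(g)^{-1}\partial,\qquad g(f\,dt)=g(f)J(g)\,dt .$$
For $h\in N$ put $\delta_h=(h(t)-t)\partial$. The \emph{depth} of $h$ is $d(h)=v(\delta_h)$.

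\begin{lemma}\label{linear}
$(i)$ The map $h\mapsto\delta_h$ induces a $G$-equivariant isomorphism $N_n/N_{2n}\to W_n/W_{2n}$.

$(ii)$ Let $h\in N_n$ and $\delta_h=e\partial$. Modulo $2n$, the operator $h-1$ is congruent to $\delta_h$ on $K$, to $\ad\delta_h$ on $W$, and to $f\,dt\mapsto(ef)'dt$ on $\Omega$.
\end{lemma}

\begin{proof}
The statement about $K$ is Taylor's formula. Together with $J(h)=1+e'$ it gives the rest of $(ii)$. Applying it to $h_1(t)$ for $h_1\in N_n$, and to $g^{-1}(t)$ for $g\in G$, gives additivity and equivariance in $(i)$. Bijectivity is clear.
\end{proof}

Suppose that an $E_r$-subspace $U$ of a semilinear $G$-module is stable under elements $h_j$, and that $t^{-n_j}(h_j-1)\to D$ where $p^r$ divides $n_j$. Then $DU\subseteq U$. If the stabiliser of $U$ is open, we may take $h_j(t)=t+t^{n_j}e$ for any $e\in K$. So, for $r\ge1$ and $U$ with open stabiliser,
\begin{equation}\label{infinitesimal}
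[W,U]\subseteq U\ \text{ if }U\subseteq W,\qquad (ef)'dt\in U\ \text{ if }e\in K\text{ and }f\,dt\in U\subseteq\Omega .
\end{equation}

\begin{lemma}\label{simple}
Let $p$ be odd. If $U\neq0$ is an additive subgroup of $W$ with $[W,U]\subseteq U$, then $U=W$.
\end{lemma}

\begin{proof}
The group $[W,U]$ is a non-zero ideal and a $K^p$-subspace. Applying $\ad\partial$ repeatedly shows that it contains $\partial$. Hence it contains $t^i\partial$ for $0\le i\le p-2$, and also $[t\partial,t^{p-1}\partial]=-2t^{p-1}\partial$.
\end{proof}

For a separable local subfield $E=k'((\pi))$, let $S_E$ be its stabiliser in $G$ and put
$$L_E=\{\delta\in W:\delta(E)\subseteq E\}=E\cdot(\pi')^{-1}\partial .$$
By the chain rule, $L_E\subseteq L_M$ for every field $M$ between $E$ and $K$.

\begin{lemma}\label{subfield}
$(i)$ There is a constant $C_0=C_0(E)$ such that, for all large $n$, the sets $\{\delta_h:h\in S_E\cap N_n\}$ and $(L_E)_n$ have the same image in $W_n/W_{2n-C_0}$.

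$(ii)$ $G$ has countably many orbits on separable local subfields.
\end{lemma}

\begin{proof}
Put $C_0=v(\pi')+1-v(\pi)\ge0$. If $h\in S_E\cap N_n$, then $(h(\pi)-\pi)(\pi')^{-1}\partial$ lies in $L_E$, and it is congruent to $\delta_h$ modulo $2n-C_0$ by Lemma \ref{linear}.

Conversely, let $\delta\in(L_E)_n$. Regard $\pi$ as a power series and put $\tau_0=t+\delta(t)$. Then $\pi(\tau_0)\equiv\pi+\delta(\pi)\pmod{v(\pi)+2n}$. For large $n$, Hensel's lemma gives $\tau\equiv\tau_0\pmod{2n+1-C_0}$ with $\pi(\tau)=\pi+\delta(\pi)$. The right side is a uniformiser of $E$, so the automorphism $t\mapsto\tau$ lies in $S_E\cap N_n$. This proves $(i)$.

Hensel's lemma also shows that every series close enough to $\pi$ lies in its $N$-orbit. So the orbit of $E$ contains a field $k'((\pi_1))$ with $\pi_1\in k[t]$.
\end{proof}

Let $H$ be an infinite closed subgroup of $G$, and let $R=\F_p[H]$ be its group algebra. By Lemma \ref{linear},
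$$X_n=\{\delta_h:h\in H\cap N_n\}+W_{2n}$$
is an $R$-submodule of $W_n$.

A \emph{scale} is a sequence $n_j\to\infty$ of multiples of $p^2$ that converges in $\widehat\Z$. The \emph{tangent group} of $H$ along a scale is the set $T$ of all limits of sequences $t^{-n_j}\delta_{h_j}$ with $h_j\in H\cap N_{n_j}$. It is an additive subgroup of $W_0$. The limit $\chi(g)=\lim(g(t)/t)^{n_j}$ exists in $E_2^\times$, and conjugating $h_j$ shows that
\begin{equation}\label{twist}
\chi(g)\,g(\delta)\in T\qquad(g\in H,\ \delta\in T).
\end{equation}
Given $h_j\in H\cap N$ of finite depths $d_j\to\infty$, some subsequence of $p^2\lfloor d_j/p^2\rfloor$ is a scale along which $t^{-n_j}\delta_{h_j}$ has a non-zero limit. In particular $H$ has a non-zero tangent group.

\section{The field of multipliers}\label{mult}

Let $F$ be $K$ or $K^p$. Let $V$ and $V^*$ be valued $F$-spaces on which $H$ acts semilinearly and isometrically. The auxiliary space $V^*$ will be zero when $p$ is odd. For $c\ge1$, let $Z_c$ be the set of $z\in F^\times$ for which some $a\in R$ satisfies
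$$v(a-z)\ge v(z)+c\ \text{ on }V,\qquad v(a)\ge v(z)+c\ \text{ on }V^* .$$
\emph{In this section we assume that every $Z_c$ contains an element of positive valuation.} The \emph{field of multipliers} is
$$E(H)=\{0\}\cup\bigcap_{c\ge1}Z_cZ_c^{-1}.$$

\begin{lemma}\label{field}
$E(H)$ is a closed $H$-stable subfield of $F$. For each $c$, all non-zero elements of $E(H)$ of sufficiently large valuation lie in $Z_c$.
\end{lemma}

\begin{proof}
The set $Z_c$ is closed under products, under the action of $H$, and under multiplication by $-1$ and by $U_c=F\cap(1+t^c\OO)$. So $\Gamma_c=Z_cZ_c^{-1}$ is an open, hence closed, $H$-stable subgroup of $F^\times$ containing $-1$.

Let $f\in E(H)\setminus\{0,-1\}$ and put $b=|v(f)|+|v(1+f)|$. Given $c$, write $f=z_1/z_2$ with $z_1,z_2\in Z_{c+b}$. Adding the corresponding elements of $R$ shows that $z_1+z_2\in Z_c$. Thus $1+f\in\Gamma_c$ for all $c$, and $E(H)$ is a field.

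Choose $z_0\in Z_c$ with $v(z_0)>0$. The group $\Gamma_c/z_0^{\Z}U_c$ is finite, and the image of $Z_c$ is a subsemigroup that generates it. So it has a finite set of representatives $z_i\in Z_c$. An element of $\Gamma_c$ of large valuation lies in some $z_iz_0^mU_c$ with $m\ge0$, and hence in $Z_c$.
\end{proof}

Call a basis $(w_i)$ of a valued $E$-space a \emph{$b$-basis} if $v(\sum z_iw_i)\le\min_i v(z_iw_i)+b$ for all $z_i\in E$. Every basis is a $b$-basis for some $b\ge0$. The property of being a $b$-basis survives small perturbations of the $w_i$, and rescaling by elements of $E^\times$.

\begin{lemma}\label{fill}
Let $E\subseteq E(H)$ be an $H$-stable local subfield and let $L$ be an $H$-stable $E$-subspace of $V$.

$(i)$ For each $b$ there is a constant $C\ge2$, depending only on $b$ and the sets $Z_c$, with the following property. Suppose that the $H$-orbit of $w\in L$ contains a $b$-basis of $L$. Then for every non-zero $\varepsilon\in L$ with $v(\varepsilon)\ge v(w)+C$ there is $a\in R$ with
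$$v(aw-\varepsilon)>v(\varepsilon),\qquad v(a)>v(\varepsilon)-v(w)\ \text{ on }V^* .$$
In particular the closure of $Rw$ contains $L_{v(w)+C}$.

$(ii)$ If $L$ has no $H$-stable subspaces other than $0$ and $L$, then one value of $b$ serves for all non-zero $w\in L$.
\end{lemma}

\begin{proof}
$(i)$ Write $\varepsilon=\sum z_i\,g_iw$ in the given basis, omitting zero terms. Then $v(z_i)\ge v(\varepsilon)-v(w)-b\ge C-b$. For large $C$, Lemma \ref{field} gives $z_i\in Z_{b+1}$. If $a_i\in R$ corresponds to $z_i$, take $a=\sum a_ig_i$. The last assertion follows by successive approximation.

$(ii)$ Every non-zero orbit spans $L$, and the projective space of $L$ is compact.
\end{proof}

\section{Proof of Theorem \ref{structure}}\label{odd}

Let $p$ be odd. The stabilisers in $(i)$ have infinite index, by \eqref{infinitesimal} and Lemmas \ref{simple} and \ref{subfield}. A non-trivial finite subgroup stabilises its fixed field, which is a proper separable local subfield. So assume that $H$ is infinite. Let $T$ be a non-zero tangent group of $H$, along a scale $(n_j)$. By \eqref{twist}, its $K^p$-span $U$ is $H$-stable. We apply Section \ref{mult} with $F=K$, $V=W$ and $V^*=0$.

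For $\delta_i=f_i\partial$, let $\Wr(\delta_1,\delta_2,\delta_3)$ be the Wronskian of $f_1,f_2,f_3$. It is non-zero if and only if the $\delta_i$ are independent over $K^p$, the field of constants of $\partial$. We use the classical identity
\begin{equation}\label{wronskian}
\sum_{\tau\in S_3}\mathrm{sgn}(\tau)\,\ad\delta_{\tau(1)}\ad\delta_{\tau(2)}\ad\delta_{\tau(3)}=-2\Wr(\delta_1,\delta_2,\delta_3),
\end{equation}
whose right side is a multiplication operator on $W$. To check it, put $w_1=f_2f_3'-f_2'f_3$ and define $w_2,w_3$ cyclically. The left side is $\sum_i\ad(f_i\partial)\ad(w_i\partial)$, which sends $e\partial$ to
$$\sum_i\big(f_iw_ie''-f_i'w_ie'+(f_i'w_i'-f_iw_i'')e\big)\partial .$$
Now $\sum f_iw_i=\sum f_i'w_i=0$ and $\sum f_i''w_i=\Wr$. Differentiating gives $\sum f_i'w_i'=-\Wr$ and $\sum f_iw_i''=\Wr$, which proves \eqref{wronskian}.

\begin{lemma}\label{oddfield}
If $\dim U\ge3$, then the assumption of Section \ref{mult} holds and $E(H)$ is a local subfield. If $\dim U\ge4$, then $E(H)$ is separable.
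\end{lemma}

\begin{proof}
Let $\delta_1,\delta_2,\delta_3\in T$ have Wronskian $z\ne0$. By Lemma \ref{linear} there are $h_{ij}\in H$ with $t^{-n_j}(h_{ij}-1)\to\ad\delta_i$ on $W$. Let $a_j\in R$ be the left side of \eqref{wronskian} with $h_{ij}-1$ in place of $\ad\delta_i$. Since $\ad\delta_i$ commutes with $t^{n_j}$, we have $t^{-3n_j}a_j\to-2z$. So for each $c$ we have $t^{3n_j}z\in Z_c$ for all large $j$. This verifies the assumption, and shows that the ratio of any two non-zero Wronskians of elements of $T$ lies in $E(H)$.

By Cramer's rule every $\delta\in T$ equals $\sum z_i\delta_i$, where $zz_i$ is the Wronskian obtained on replacing $\delta_i$ by $\delta$. Hence
$$T\subseteq E(H)\delta_1+E(H)\delta_2+E(H)\delta_3 .$$
If $E(H)\subseteq K^p$, this forces $\dim U=3$. If $E(H)$ were finite, then $T$ would be finite. By \eqref{twist}, the ratios of non-zero elements of $T$ would then form a finite $H$-stable subset of $K$. It would contain $f_1/f_2\notin k$, contrary to \eqref{fixed}.
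\end{proof}

\begin{lemma}\label{oddfill}
Suppose that $\dim U\ge3$. Let $M\supseteq E(H)$ be an $H$-stable separable local subfield, and suppose that $L_M$ has no $H$-stable $E(H)$-subspaces other than $0$ and $L_M$. Then $H$ is open in $S_M$.
\end{lemma}

\begin{proof}
Let $h\in H$ have large depth $n$. By Lemma \ref{subfield} there is $w\in L_M$ with $w\equiv\delta_h\pmod{2n-C_0}$. Apply Lemma \ref{fill} to $w$, and recall that $R\delta_h\subseteq X_n$. For every $\varepsilon\in L_M$ with
$$n+C\le v(\varepsilon)<2n-C_0$$
we obtain $h_1\in H\cap N$ with $v(\delta_{h_1}-\varepsilon)>v(\varepsilon)$. In particular $H$ has an element whose depth exceeds $n$ by a bounded positive amount, and we may repeat the argument with that element. For large $n$ the resulting ranges overlap. So for all large $m$ the groups $H\cap N_m$ and $S_M\cap N_m$ have the same image in $N_m/N_{m+1}$. As $H$ is closed, it contains $S_M\cap N_m$ for large $m$.
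\end{proof}

Suppose that $H$ stabilises none of the objects in $(i)$. Then $U=W$ has dimension $p\ge3$. So $E(H)=M^{p^r}$ for an $H$-stable separable local subfield $M$, which must be $K$. Lemma \ref{oddfill} now shows that $H$ is open in $S_K=G$. This proves $(i)$.

For $(ii)$ we may assume that $\dim U\ge4$. Then $M=E(H)$ is separable and $L_M$ has dimension $1$ over it, so Lemma \ref{oddfill} applies again. This completes the proof of Theorem \ref{structure}.

\section{Closed subgroups in characteristic $2$}\label{even}

In this section $p=2$ and $F=K^2$. Every derivative lies in $F$, so
$$A=F\partial\subset W\qquad\text{and}\qquad B=F\,dt\subset\Omega$$
are $G$-stable. The valuations of their non-zero elements are the odd integers. There are $G$-equivariant additive surjections
$$\dv:W\to F,\ \ f\partial\mapsto f',\qquad\text{and}\qquad F\to B,\ \ f\mapsto d\sqrt f,$$
with kernels $A$ and $K^4$. The first maps $W_n$ onto $F_n$. For the second, $f\in K^4+F_n$ if and only if $v(d\sqrt f)\ge n/2$. Let $\partial_2$ be the derivation $d/d(t^2)$ of $F$; its values lie in $K^4$. If $h\in N$ and $\delta_h=e\partial$, then squaring Taylor's formula gives
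\begin{equation}\label{taylor}
h-1\equiv e^2\partial_2\pmod{4d(h)}\quad\text{on }F .
\end{equation}

We also need a characteristic $2$ form of the Schwarzian derivative (a related invariant appears in \cite{SY}). Let $f^{[i]}$ denote the $i$-th Hasse derivative of $f$. For $g\in G$ put $\gamma=g(t)$ and $\xi=\sqrt{\gamma'}$, and define
$$\sigma(g)=\Big(\frac{\gamma^{[2]}}{\gamma'}+\frac{\xi'}{\xi}\Big)dt .$$
By the chain rule each summand is a cocycle, so $\sigma(gh)=\sigma(g)+g\sigma(h)$. Since $(\xi')^2=(\xi^2)^{[2]}=\gamma^{[3]}$, both terms in the bracket have derivative $\gamma^{[3]}/\gamma'$. Hence $\sigma(g)\in B_1$. The definition gives
\begin{equation}\label{sigma}
\sigma(h)\equiv d\sqrt{\dv\delta_h}\pmod n\qquad(h\in N_n).
\end{equation}

The \emph{test modules} over $E_r$, for $r\ge1$, are the semilinear $G$-modules $W$, $\Omega$, $\Hom_{E_r}(A,B)$ and $B\oplus F$. The action on the last of these is $g(\beta,f)=(g\beta+g(f)\sigma(g),g(f))$.

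\begin{theorem}\label{two}
Let $p=2$ and let $H$ be an infinite closed subgroup of $G$. Suppose that

$(a)$ $H$ stabilises no separable local subfield other than $K$, and

$(b)$ every subspace of a test module with finite $H$-orbit has open stabiliser in $G$.

\noindent Then $H$ is open.
\end{theorem}

We assume $(a)$ and $(b)$ for the rest of the section. The plan is to show that $H$ fills up the three pieces $A$, $F/K^4$ and $K^4$ of $W$.

\begin{lemma}\label{generic}
$(i)$ A non-zero $E_r$-subspace of $W$ (resp.\ $\Omega$) with finite $H$-orbit contains $A$ (resp.\ $B$).

$(ii)$ If $r\ge3$, then no bijection $\theta\in\Hom_{E_r}(A,B)$ spans an $H$-stable line.

$(iii)$ No $\omega\in B$ satisfies $g\omega+\sigma(g)=\omega$ for all $g\in H$.
\end{lemma}

\begin{proof}
$(i)$ This follows from $(b)$ and \eqref{infinitesimal}, since $[e\partial,f\partial]=(ef)'\partial$.

$(ii)$ Such a line has open stabiliser. For $f\in F$, let $h_j(t)=t+t^{n_j+1}f$ with $n_j=2^rj$. Then $t^{-n_j}(h_j-1)\to f$ on $A$ and on $B$. So $f\theta-\theta f=z\theta$ for some $z\in E_r$. Raising $\theta^{-1}f\theta=f+z$ to the power $2^r$ gives $z=0$. Thus $\theta$ is $F$-linear, say $\theta(\partial)=e^2dt$. Since $(g\theta g^{-1})(\partial)=(g(e)J(g))^2dt$, the $K^4$-line spanned by $e\,dt$ is $H$-stable. This contradicts $(i)$.

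$(iii)$ Otherwise the $F$-line spanned by $(\omega,1)$ has open stabiliser, so $\sigma(h)=(h-1)\omega$ for all $h\in N$ of large depth $n$. But if $n\equiv2$ modulo $4$, then $v(\sigma(h))=n/2$ by \eqref{sigma}, whereas $v((h-1)\omega)\ge n+v(\omega)$.
\end{proof}

For $h\in N$ let $\ell(h)$ be the valuation of the operator $h-1$ on $B$. By \eqref{taylor},
$$\ell(h)=\min\{v(J(h)-1),\,2d(h)\}.$$
The sets $N^{(n)}=\{h\in N:\ell(h)\ge n\}$ are normal subgroups of $G$, and $N_{2n}\le N^{(2n)}\le N_n$. We apply Section \ref{mult} with $V=A\oplus B$ and $V^*=F$.

\begin{lemma}\label{evenfield}
There are $u_j\in H\cap N$ and $z_j\in F^\times$ with $v(z_j)\to\infty$ such that $z_j^{-1}(u_j-1)$ tends to $1$ on $A\oplus B$ and to $0$ on $F$. Moreover $E(H)\supseteq E_r$ for some $r\ge3$.
\end{lemma}

\begin{proof}
First, the set of depths of elements of $H$ has bounded gaps. Otherwise, using depths followed by longer and longer gaps, we obtain a non-zero tangent group whose non-zero elements have valuation less than $4$. It is finite, so by \eqref{twist} some $K^4$-line of $W$ has finite $H$-orbit. This contradicts Lemma \ref{generic}$(i)$.

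Hence the function $\phi(n)=\log[H\cap N:H\cap N^{(4n)}]$ exceeds $2\eta n$ for some $\eta>0$ and all large $n$. For each $j$ there is therefore $m_j\ge j$ with
\begin{equation}\label{sun}
\phi(m_j+i)-\phi(m_j)\ge\eta i\qquad(1\le i\le j).
\end{equation}
Indeed, if there were not, then chaining the failures of \eqref{sun} would give $\phi(n)\le\eta n+\phi(j)$ for infinitely many $n$. Put $n_j=4m_j$.

Let $\mathcal D=F+K^4\partial_2$, regarded as a valued space of $K^4$-linear operators on $B=F\,dt$. If $h\in N^{(n)}$ and $\delta_h=e\partial$, then $v(e')\ge n$, so $e\in F+t^{n+1}\OO$. By \eqref{taylor}, $h-1$ is congruent modulo $2n$ to an element of $\mathcal D_n$. So for $i\le n_j$ the map $h\mapsto t^{-n_j}(h-1)$ embeds $N^{(n_j)}/N^{(n_j+i)}$ in $\mathcal D_0/\mathcal D_i$. Pass to a subsequence which is a scale, and along which the image of $H\cap N^{(n_j)}$ is eventually constant for each $i$. Let $\mathcal T\subseteq\mathcal D_0$ be the group of limits of $t^{-n_j}(h_j-1)$ with $h_j\in H\cap N^{(n_j)}$. It is infinite by \eqref{sun}. As in \eqref{twist}, it is stable under $D\mapsto\chi(g)gDg^{-1}$ for $g\in H$.

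If $D=f+z\partial_2\in\mathcal D$, then $D^2$ is the scalar $f^2+z\partial_2(f)\in K^4$. We claim that $D^2$ takes infinitely many values on $\mathcal T$. If not, it vanishes on the non-zero group $\mathcal T\cap\mathcal D_i$ for large $i$. This group then consists of commuting nilpotent $2\times2$ matrices over $K^4$. Their common kernel is an $H$-stable $K^4$-line in $B$, contrary to Lemma \ref{generic}$(i)$.

Let $D=\lim t^{-n_j}(h_j-1)\in\mathcal T$ with $D^2\ne0$. Put $u_j=h_j^2$ and $z_j=t^{2n_j}D^2$. Since $u_j-1=(h_j-1)^2$, we have $z_j^{-1}(u_j-1)\to1$ on $B$. Evaluating at $dt$ and at $t^2dt$ gives
\begin{equation}\label{torus}
z_j^{-1}(J(u_j)-1)\to1,\qquad 2d(u_j)-v(z_j)\to\infty .
\end{equation}
These imply the stated limits on $A$ and on $F$. So for each $c$ we have $z_j\in Z_c$ for all large $j$. Thus $E(H)$ contains the ratios of the non-zero values of $D^2$, and is infinite. By $(a)$ it equals some $E_r$, and we may increase $r$.
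\end{proof}

Fix this $r$ and put $E=E_r$. By Lemma \ref{generic}$(i)$, the $E$-spaces $A$ and $B$ have no proper non-zero $H$-stable subspaces.

\begin{lemma}\label{pair}
There is a constant $C$ such that, for all non-zero $\alpha\in A$ and $\beta\in B$, the closure of $R(\alpha,\beta)$ contains $A_{v(\alpha)+C}\oplus B_{v(\beta)+C}$.
\end{lemma}

\begin{proof}
For $\lambda,\nu\in2^r\widehat\Z$, twist the action of $g\in H$ on $A$ by $(g(t)/t)^\lambda$ and on $B$ by $(g(t)/t)^\nu$. These scalars lie in $E$. If $\alpha_0,\beta_0\neq0$, then the twisted orbit of $(\alpha_0,\beta_0)$ spans $A\oplus B$ over $E$. Indeed, otherwise its span is the graph of a bijection excluded by Lemma \ref{generic}$(ii)$. By compactness there is $b$ such that this orbit contains a $b$-basis for all $\lambda,\nu$ and all $\alpha_0,\beta_0$ with valuations in $[0,2^r)$.

Now write $(\alpha,\beta)=(t^\lambda\alpha_0,t^\nu\beta_0)$ with $\lambda,\nu\in2^r\Z$ and $\alpha_0,\beta_0$ as above. Subtract $\lambda$ and $\nu$ from the valuations of $A$ and $B$. This does not change the sets $Z_c$, and the orbit of $(\alpha,\beta)$ now contains a $b$-basis. Apply Lemma \ref{fill}$(i)$.
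\end{proof}

Define the \emph{purity} of $h\in N\setminus\{1\}$ to be $v(\dv\delta_h)-d(h)$. It is at least $c$ if and only if $\delta_h\in A+W_{d(h)+c}$.

\begin{lemma}\label{oddlayers}
Let $c\ge1$. For every non-zero $\varepsilon\in A$ of sufficiently large valuation there is $h\in H\cap N$ of purity at least $c$ with $v(\delta_h-\varepsilon)>v(\varepsilon)$. Consequently $A_n\subseteq X_n+W_{n+c}$ for all large $n$.
\end{lemma}

\begin{proof}
We first find elements of $H$ whose depth and purity both tend to infinity. Let $T$ be a non-zero tangent group. If $T\subseteq A$, we are done. Otherwise $T$ spans $W$ over $F$, by Lemma \ref{generic}$(i)$. Then there are $\delta_1,\delta_2\in T$ with $0\ne[\delta_1,\delta_2]\in A$. Let $h_j$ be the commutators of elements of $H$ approximating $\delta_1$ and $\delta_2$. By Lemma \ref{linear}$(ii)$ we have $t^{-2n_j}\delta_{h_j}\to[\delta_1,\delta_2]$, so the $h_j$ will do.

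Let $C$ be given by Lemma \ref{fill} for $L=A$. Let $h\in H$ have depth $n>6C$ and purity $\gamma>3C$. Choose $w\in A$ with $w\equiv\delta_h\pmod{n+3C+1}$. For $\varepsilon\in A$ with $C\le v(\varepsilon)-n\le3C$, let $a\in R$ be as in Lemma \ref{fill}. Then
$$v(a\delta_h-\varepsilon)>v(\varepsilon),\qquad v(\dv(a\delta_h))=v(a\dv\delta_h)\ge v(\varepsilon)+\gamma+1 .$$
As $a\delta_h\in X_n$, the group $H$ has an element with the leading term of $\varepsilon$ and purity at least $\min\{\gamma+1,n-3C\}$. Iterating this step reaches every leading term of large odd valuation, with purity tending to infinity.
\end{proof}

Given $\Delta\ge1$, call $n$ \emph{$\Delta$-good} if $\dv X_n\not\subseteq K^4+F_{n+\Delta}$.

\begin{lemma}\label{good}
For some $\Delta$ there are infinitely many $\Delta$-good integers.
\end{lemma}

\begin{proof}
Put $s(h)=v(\sigma(h))$.

\emph{Step 1: $\ell(h)-s(h)$ is unbounded above on $(H\cap N)\setminus\{1\}$.} Suppose not. With $u_j,z_j$ as in Lemma \ref{evenfield}, the sequence $z_j^{-1}\sigma(u_j)$ is bounded, so we may assume that it converges to some $\omega\in B$. Fix $g\in H$, and put $\tilde u_j=gu_jg^{-1}$ and $\tilde z_j=g(z_j)$. The cocycle identity gives
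\begin{equation}\label{conj}
\sigma(ghg^{-1})=g\sigma(h)+(1-ghg^{-1})\sigma(g),
\end{equation}
so $\tilde z_j^{-1}\sigma(\tilde u_j)\to\tilde\omega:=g\omega+\sigma(g)$. Write $u_j\tilde u_j=\tilde u_ju_j\kappa_j$. Then
$$\tilde u_ju_j\,\sigma(\kappa_j)=(u_j-1)\sigma(\tilde u_j)-(\tilde u_j-1)\sigma(u_j).$$
After division by $z_j\tilde z_j$, the right side tends to $\tilde\omega-\omega$. On the other hand $\tilde u_ju_j(\kappa_j-1)$ is the additive commutator of $u_j-1$ and $\tilde u_j-1$, so $\ell(\kappa_j)-v(z_j\tilde z_j)\to\infty$. By our supposition the same holds with $s$ in place of $\ell$. Hence $\tilde\omega=\omega$ for all $g\in H$, contrary to Lemma \ref{generic}$(iii)$.

\emph{Step 2.} By \eqref{conj}, $\sigma$ induces an equivariant homomorphism $N^{(n)}\to B/B_n$. Put $C_1=C+1$, with $C$ as in Lemma \ref{pair}. Let $P_1\le P\le H\cap N^{(n)}$ be normal subgroups of $H$ such that $P/P_1$ embeds equivariantly in some $A_m/A_{m'}$. We claim that
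\begin{equation}\label{pass}
\text{if $h\in P$ and $s(h)+C_1<n$, then some $h_1\in P_1$ has $s(h_1)\le s(h)+C_1$.}
\end{equation}
Indeed, take the image of $P$ in $A_m/A_{m'}\oplus B/B_n$. Its preimage in $A_m\oplus B$ is a closed $R$-submodule containing $(\alpha,\sigma(h))$ for some $\alpha\ne0$. By Lemma \ref{pair} it contains $0\oplus B_{s(h)+C}$, which proves \eqref{pass}.

Let $\psi(n)=\min\{s(h):h\in H\cap N_n\}$. By \eqref{sigma} we have $\psi(n)\ge n/2$. For even $n$, Lemma \ref{linear} embeds $N^{(n)}/N_n$ in $A_{n/2}/A_n$. So Step 1 and \eqref{pass} show that $n-\psi(n)$ is unbounded above.

\emph{Step 3.} By \eqref{torus} we may fix $u\in H\cap N$ with $\ell(u)<2d(u)$. Then $u-1$ raises valuations by exactly $\ell(u)$ on $B$, and by at least $4d(u)$ on $K^4$. Choose $m$ with $m\ell(u)+C_1<2md(u)$, and put $\Delta=4md(u)$.

Suppose that $n-\psi(n)>\Delta/2$, so that $n>\Delta$, and that $n$ is not $\Delta$-good. Choose $h\in H\cap N_n$ with $s(h)=\psi(n)$. Apply the map $h\mapsto uhu^{-1}h^{-1}$ to it $m$ times, and call the result $h_0$. This applies $(u-1)^m$ to $\sigma(h)$ modulo $n$, and to $\delta_h$ modulo $2n$. Hence
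$$s(h_0)=\psi(n)+m\ell(u),\qquad\dv\delta_{h_0}\in F_{n+\Delta}.$$
Now use \eqref{pass} with $P=\{h\in H\cap N_n:\delta_h\in A+W_{n+\Delta}\}$ and $P_1=H\cap N_{n+\Delta}$. It gives
$$\psi(n+\Delta)<\psi(n)+\Delta/2 .$$
So replacing $n$ by $n+\Delta$ preserves the inequality $n-\psi(n)>\Delta/2$, and decreases the non-negative integer $2\psi(n)-n$. After finitely many steps we reach a $\Delta$-good integer. By Step 2 we may start from arbitrarily large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Fix $\Delta$ as in Lemma \ref{good}. If $n$ is large and $\Delta$-good, then Lemma \ref{oddlayers} lets us cancel the terms of odd valuation below $n+\Delta$ in any element of $X_n$. So $H$ contains an element $u$ of even depth $d_0$, which we fix. Below, $C_2,C_3,C_4$ are positive integers independent of $n$.

Let $n$ be large and $\Delta$-good. Put $Y=\dv X_n$, a closed $R$-submodule of $F_n$, and choose $f_0\in Y\setminus(K^4+F_{n+\Delta})$. Lemma \ref{pair}, with $\beta=d\sqrt{f_0}$, gives $F_{n+C_2}\subseteq Y+K^4$. For odd $i$, the series $(u-1)t^{2i}$ has valuation $2(i+d_0)$, and $i+d_0$ is odd. So $u-1$ maps $F_m$ into $F_{m+2d_0}$, and does so surjectively modulo $K^4$. Applying its powers, we obtain
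\begin{equation}\label{top}
F_m\subseteq Y+(K^4\cap F_{m-C_3})\qquad(m\ge n+C_2).
\end{equation}

Next let $h\in H$ have odd depth $d$ and purity $\gamma$. Write $\delta_h=(e_0+e_1)\partial$ with $e_0\in F$ and $e_1\in tF$. We have $n-2\le v(\partial_2f_0)<n+\Delta-2$. So by \eqref{taylor} the element $(h-1)f_0\in Y$ is congruent to $z=e_0^2\,\partial_2f_0\in K^4$ modulo $v(z)+\min\{2\gamma,2d-\Delta\}$. By Lemma \ref{oddlayers}, every leading term in $K^4$ whose valuation exceeds $n$ by a large enough constant occurs for such a $z$, with this minimum greater than $C_3$. Together with \eqref{top}, this gives $F_m\subseteq Y+F_{m+1}$ for all $m\ge n+C_4$. Hence $F_{n+C_4}\subseteq Y$.

Put $c=2C_4+5$. For large $n$, Lemma \ref{oddlayers} now gives
$$W_{n+C_4}\subseteq X_n+A_n\subseteq X_n+W_{n+c}.$$
So $H\cap N_m$ maps onto $N_m/N_{m+1}$ for $n+C_4\le m<n+c$. The first such $m$ that is congruent to $2$ modulo $4$ is again $\Delta$-good, and we may repeat the argument with it. The resulting ranges overlap. Thus $H\cap N_m$ maps onto $N_m/N_{m+1}$ for all large $m$, and $H$ is open.
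\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{algebras}}\label{proofmain}

Now $p$ is arbitrary. For a local subfield $E=k'((\pi))$ and a valued $E$-space $V$, put
$$V[n,c]=V_n/V_{n+c},\qquad\rho(V)=\dim_EV/[K:E].$$
Since $V_{n+v(\pi)}=\pi V_n$, we have $\log_q|V[n,c]|=\rho(V)c+O(1)$, with a constant depending only on $E$ and $\dim V$. For a subspace $L$, the sequence $0\to L[n,c]\to V[n,c]\to(V/L)[n,c]\to0$ is exact.

Call automorphisms $g_1,\dots,g_m$ of $E$ \emph{$b$-separated} if there are $z_1,\dots,z_m\in E\cap\OO$ with $v(\det(g_iz_j))\le b$. By Dedekind's lemma, distinct automorphisms are $b$-separated for some $b$.

\begin{lemma}\label{dedekind}
Let $g_1,\dots,g_m$ be semilinear isometries of $V$ that are $b$-separated on $E$. Then their group $Y$ of common fixed points in $V[n,c]$ satisfies $\log_q|Y|\le\rho(V)c/m+O(1)$, with a constant depending only on $b$, $E$ and $\dim V$.
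\end{lemma}

\begin{proof}
Consider the map $Y^m\to V[n,c]$ given by $(w_j)\mapsto\sum z_jw_j$. If $(w_j)$ lies in its kernel, then $\sum_jg_i(z_j)w_j=0$ for all $i$. So the determinant annihilates each $w_j$, and $w_j$ is represented in $V_{n+c-b}$. Therefore $|Y|^m\le|V[n,c]|\cdot|V[n+c-b,b]|^m$.
\end{proof}

We will apply this through the following observation. Let $(\nu_n)$ be a non-decreasing sequence and let $b$ be a constant.
\begin{equation}\label{growth}
\text{If $\nu_{n+c}\le q^{\theta c+b}\nu_n$ for every $c$ and all $n\ge n_0(c)$, then $\nu_n\le q^{\theta n+o(n)}$.}
\end{equation}
For $x\in G$, let $m(x)$ be the order of $x$ if this is finite, and let $m(x)=3$ otherwise.

\begin{lemma}\label{fpr}
Let $E\ne K$ be a separable local subfield, and put $S=S_E$ and $\beta=1-1/[K:E]$. Then $\mu(SN_n)=q^{-\beta n+O(1)}$. For $x\in G$, the set
$$\Phi(x)=\{a\in G:a^{-1}xa\in S\}$$
is a countable union of sets, each of which meets at most $q^{\beta n/m(x)+o(n)}$ left cosets of $SN_n$.
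\end{lemma}

\begin{proof}
The first statement follows from Lemma \ref{subfield}$(i)$, since $\rho(L_E)=1-\beta$.

Put $m=m(x)$. For $a\in\Phi(x)$ write $x_a=a^{-1}xa$. If $x$ has finite order, let $i$ be the order of $x_a$ on $E$ and let $M$ be the fixed field of $x_a^i$. Otherwise let $i=m$ and $M=K$. In both cases $M$ is an $x_a$-stable field containing $E$, with $[K:M]=m/i$. Moreover $1,x_a,\dots,x_a^{i-1}$ are $b$-separated on $E$ for some $b$. Fix $i$ and $b$, and let $\Phi$ be the corresponding subset of $\Phi(x)$. Let $\nu_n$ be the number of cosets of $SN_n$ that meet $\Phi$.

Fix $c$, let $n$ be large, and let $a\in\Phi$. Every element of $\Phi\cap aSN_n$ has the form $ahs$ with $h\in N_n$ and $s\in S$. Then $h^{-1}x_ah\in S$, so $h^{-1}x_ahx_a^{-1}\in S\cap N_n$. Lemmas \ref{linear} and \ref{subfield} give
$$(x_a-1)\delta_h\in L_E+W_{n+c}.$$
If $x$ has finite order, then $x_a^i$ and $h^{-1}x_a^ih$ lie in the finite group $\Aut(K/E)$ and agree modulo $N_n$. So they are equal, and $h$ stabilises $M$. There are finitely many possibilities for $M$. So in all cases $\delta_h\in L_M+W_{n+c}$, once $n$ exceeds a bound independent of $a$.

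Thus $\delta_h$ defines a fixed point of $x_a$ in $(L_M/L_E)[n,c]$. By Lemma \ref{subfield}$(i)$, this point determines the coset $ahSN_{n+c}$. Lemma \ref{dedekind} gives $\nu_{n+c}\le q^{\theta c+O(1)}\nu_n$, where
$$\theta=\frac{\rho(L_M/L_E)}{i}=\frac1m-\frac{1}{i[K:E]}\le\frac\beta m .$$
Now apply \eqref{growth}.
\end{proof}

\begin{lemma}\label{finite}
Let $y\in G$ have infinite order and act semilinearly on a finite-dimensional $E_r$-space $V$. Then $y$ stabilises only finitely many subspaces of $V$.
\end{lemma}

\begin{proof}
Fixed vectors of a semilinear map that are independent over the fixed field are independent over $E_r$. The fixed field is finite by \eqref{fixed}. Applying this to spaces of linear maps, we see that there are finitely many $y$-equivariant linear maps between any two finite-dimensional semilinear modules. By the Jordan--H\"older theorem, $V$ therefore has finitely many simple submodules. Induction on $\dim V$ completes the proof.
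\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For odd $p$, let $W$ be the only test module over each $E_r$. Fix $y$ of infinite order, and suppose that $H=\langle x,y\rangle$ is not open. By Theorems \ref{structure} and \ref{two}, one of two cases occurs.

In the first case, $H$ has a finite orbit on the subspaces of a test module, containing a subspace $U$ whose stabiliser in $G$ is not open. Both $U$ and $xU$ are stable under a positive power of $y$. By Lemma \ref{finite} they belong to a countable set that depends only on $y$. So $x$ lies in one of countably many cosets of closed subgroups of infinite index. These cosets have measure $0$.

In the second case, $H$ stabilises $aE$, where $a\in G$ and $E\neq K$ belongs to a fixed countable set of separable local subfields (Lemma \ref{subfield}$(ii)$). In the notation of Lemma \ref{fpr}, we have $a\in\Phi(y)$ and $x\in aSN_na^{-1}$ for all $n$. As $a$ ranges over one of the countably many pieces of $\Phi(y)$, these $x$ are confined to a set of measure at most $q^{\beta n/3-\beta n+o(n)}$, which tends to $0$. This proves the first assertion.

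By Fubini's theorem, it remains to show that the elements of finite order form a null set. Such an element $y$ lies in the finite group $\Aut(K/E)$, where $E$ is its fixed field. So there are countably many conjugacy classes of them, by Lemma \ref{subfield}$(ii)$. The group $S_E$ is infinite and normalises $\Aut(K/E)$, so the centraliser $C_G(y)$ is infinite. The class of $y$ has measure at most $|C_G(y)N_n/N_n|^{-1}$, which tends to $0$. Hence $Q(G,2)=1$, and the same follows for every open subgroup of $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{algebras}]
$(i)$ The normalisation of $\Lambda$ is finite over $\Lambda$, and is isomorphic to $k_1[[t]]$ for a finite field $k_1$. So $\Lambda$ contains $t^nk_1[[t]]$ for some $n$. The group $\Aut(\Lambda)$ is the stabiliser of $\Lambda$ in $\Aut(k_1[[t]])$, and is therefore open there. Apply Theorem \ref{main}.

$(ii)$ Two random elements of $\Aut_k(\OO)$ almost surely generate a subgroup of finite index. Choose $b$ so that this index is at most $b$ with probability at least $1-\epsilon$. Now pass to the quotient $\Aut_k(k[t]/(t^n))$.
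\end{proof}

\section{Proof of Theorem \ref{classes}}\label{proofclasses}

Let $p$ be odd, and put $y_g=gyg^{-1}$ and $H_g=\langle x,y_g\rangle$. The hypothesis gives
$$\frac1{m(x)}+\frac1{m(y)}\le\frac56 .$$
We show that each alternative in Theorem \ref{structure}$(i)$ holds only for a null set of $g$.

Suppose that $H_g$ stabilises $aE$, where $E\ne K$ belongs to a fixed countable set of separable local subfields. Then $a\in\Phi(x)$ and $g^{-1}a\in\Phi(y)$, so $g\in\Phi(x)\Phi(y)^{-1}$. Choose one piece of $\Phi(x)$ and one of $\Phi(y)$ as in Lemma \ref{fpr}. The corresponding $g$ are covered by at most $q^{5\beta n/6+o(n)}$ sets of the form $a_1SN_na_2^{-1}$. Each of these has measure $q^{-\beta n+O(1)}$. So such $g$ form a null set. This includes all $g$ for which $H_g$ is finite.

Now fix $r\ge1$ and $0<d<p^r$, and put $E=E_r$. It remains to treat those $g$ for which $H_g$ is infinite and stabilises a $d$-dimensional $E$-subspace of $W$. Call two such subspaces $U$ and $U_1$ \emph{$n$-close} if $U_1=(1+\alpha)U$ for an $E$-linear map $\alpha:W\to W$ with $v(\alpha)\ge n$. For $n\ge1$ this is an equivalence relation with open classes on the compact Grassmannian, so it has finitely many classes.

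Given $U$, let $V=\Hom_E(U,W/U)$. For $\delta\in W$ let $\bar\delta\in V$ be induced by $\ad\delta$. The map $\delta\mapsto\bar\delta$ is $E$-linear and commutes with the stabiliser of $U$. Let $L$ be its kernel and $I$ its image. Then $\rho(L)+\rho(I)=1$, and $\rho(I)\ge p^{-r}$ by Lemma \ref{simple}.

\begin{lemma}\label{chart}
Let $c\le n$. Send $(1+\alpha)U$ to the element of $V[n,c]$ induced by $\alpha$. This identifies the $(n+c)$-classes within the $n$-class of $U$ with $V[n,c]$, equivariantly for the stabiliser of $U$. An element $h\in N_n$ acts on these classes as translation by $\bar\delta_h$.
\end{lemma}

\begin{proof}
Since the valuation is discrete, every subspace of $W$ has a $0$-basis that extends to a $0$-basis of $W$. So $\alpha$ induces zero in $V[n,c]$ if and only if it is congruent modulo $n+c$ to a map preserving $U$. The first assertion follows because $(1+\alpha_1)(1+\alpha_2)\equiv1+\alpha_1+\alpha_2\pmod{2n}$.

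For the second, take such a basis of $W$ adapted to $U_1=(1+\alpha)U$. The $E$-linear map that agrees with $h$ on this basis carries $U_1$ to $hU_1$. By Lemma \ref{linear} it is congruent to $1+\ad\delta_h$ modulo $2n$.
\end{proof}

For $b\ge1$, let $\mathcal Z_b$ be the set of pairs $(g,U)$ such that $H_g$ stabilises $U$ and the following conditions hold.
\begin{itemize}
\item The families $(x^i)_{0\le i<m(x)}$ and $(y_g^i)_{0\le i<m(y)}$, and some family of $7p^{2r}$ words in $x$ and $y_g$, are each $b$-separated on $E$.
\item For all $\delta\in W$ and all $n$, if $v(\bar\delta)\ge n$ then $\delta\in L+W_{n-b}$.
\end{itemize}
Since $G$ acts faithfully on $E$, every pair under consideration lies in some $\mathcal Z_b$. Fix $b$. An \emph{$n$-cell} is the product of a coset of $N_n$ and an $n$-class of subspaces. Let $\nu_n$ be the number of $n$-cells that meet $\mathcal Z_b$.

Let $(g,U)$ and $(hg,U_1)$ be points of $\mathcal Z_b$ in the same $n$-cell, and let $c\le n$. The $(n+c)$-cell of the second point is determined by the image $\delta$ of $\delta_h$ in $W[n,c]$ and the coordinate $\varphi\in V[n,c]$ of $U_1$. Now $x$ stabilises $U_1$, and $y_g$ stabilises $h^{-1}U_1$. So Lemma \ref{chart} gives
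$$x\varphi=\varphi,\qquad y_g(\varphi-\bar\delta)=\varphi-\bar\delta .$$
The solutions $(\delta,\varphi)$ of these equations form a group, whose order we bound in three steps.

First, the image of $\varphi$ in $(V/I)[n,c]$ is fixed by $x$ and $y_g$. Since $\rho(V)\le p^r$, Lemma \ref{dedekind} leaves at most $q^{c/(7p^r)+O(1)}$ possibilities for it. Second, if this image vanishes, then $\varphi$ and $\varphi-\bar\delta$ lie in $I[n,c]$ and are fixed by $x$ and $y_g$ respectively. The same lemma leaves at most $q^{5\rho(I)c/6+O(1)}$ possibilities for this pair. Third, if both vanish, then $\bar\delta=0$, and there are at most $q^{\rho(L)c+O(1)}$ possibilities for $\delta$.

Hence $\nu_{n+c}\le q^{\theta c+O(1)}\nu_n$, where
$$\theta=1-\frac1{6p^r}+\frac1{7p^r}<1 .$$
By \eqref{growth}, the projection of $\mathcal Z_b$ to $G$ is covered by $q^{\theta n+o(n)}$ cosets of $N_n$. Each has measure $q^{-n+O(1)}$, so the projection is a null set. Taking the union over $r$, $d$ and $b$ completes the proof of Theorem \ref{classes}.

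\end{document}
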